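\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\codim}{codim}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Gauss--Bonnet inequalities in all dimensions]{Gauss--Bonnet inequalities with scalar curvature in all dimensions: cubes, polytopes and spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an oriented Riemannian $n$-manifold mapped to a cube, a convex polytope or a sphere of dimension $n-2$. We look for surfaces, homologous to the pullback of a point, that obey a Gauss--Bonnet inequality with the scalar curvature of $X$ in place of their own. Neither a bound on $n$ nor a spin structure is needed.

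For cubes we obtain, for {\it all} $n$, the inequality proved by Gromov and Zhu for $n\leq 7$. For polytopes we prove Gromov's conjecture on the $2$-systole of $S^2\times P$, which Wang and Xie had settled for polygons. For spheres, a special case of our result reads as follows.

{\sf Let $g$ be a metric on $S^2\times S^2$ with $Sc(g)\geq 4$, such that the projection to the second factor, taken with the unit round metric, does not increase distances. Then the infimum of the areas of homologically non-trivial $2$-spheres is at most $4\pi$.}

The product of two unit spheres shows that this is sharp.
\end{abstract}
\maketitle

\section{Statement of the Main Results}

All manifolds below are oriented and $n\geq3$. The mean curvature $H$ of a boundary is taken with respect to the outward unit normal $\vec n$, so that $H>0$ for Euclidean balls. By $\|T\|$ we mean the {\it trace norm} of a linear map $T$, that is, the sum of its singular values.

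We begin in the setting of \cite{GZ}. Let $X$ be a compact connected Riemannian $n$-manifold whose smooth boundary is the union of two compact piecewise smooth domains with a common boundary, the {\it effective} part $\partial_{eff}$ and the {\it side} part $\partial_{side}$. Given a continuous map
$$\phi:(X,\partial_{eff})\to\left([-1,1]^{n-2},\partial[-1,1]^{n-2}\right),$$
write $h\in H_2(X,\partial_{side})$ for the pullback class of an interior point, and put
$$\partial_{\pm,i}=\partial_{eff}\cap\{\phi_i=\pm1\},\quad d_i=\dist(\partial_{-,i},\partial_{+,i}),\quad
C_n(d_i)=\frac{4(n-1)\pi^2}{n}\sum_{i=1}^{n-2}\frac1{d_i^2}.$$

\begin{theorem}\label{cube}
In every dimension $n\geq3$, the class $h$ contains a smooth embedded surface with boundary in $\partial_{side}$, each connected component $S$ of which satisfies
$$\int_S Sc(X)+2\int_{\partial S}H(\partial_{side})<4\pi\chi(S)+C_n(d_i)\cdot\area(S).$$
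\end{theorem}

\begin{remark}
For $n\le7$, and with ``$\le$'', this is the main theorem of Gromov and Zhu \cite{GZ}; it goes back to the area bounds in \cite{BBN,Zhu}. The closest results in higher dimensions have no side boundary. Bi and Zhu \cite[Theorem C]{BZ} bound the $2$-systole by $8\pi/(\min Sc-C_n(d_i))$ for $n\le13$, and for $n\ge14$ they need $\frac{25(n-1)}{23n+26}$ in place of the optimal factor $\frac{n-1}{n}$. Bi \cite{Bi} obtains the optimal factor for all $n$ in Gromov's inequality for the $n$-cube, which concerns distances only.
\end{remark}

The distances $d_i$ enter the proof through a map to $\R^{n-2}$, and other maps can be used as well. In the next statement $Y$ is a Riemannian $n$-manifold which may be non-compact or incomplete and may have a boundary. For a proper smooth map $f:Y\to\R^{n-2}$, let $[f]\in H_2(Y,\partial Y)$ be the class of a regular fibre.

\begin{theorem}\label{potential}
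Let $f:Y\to\R^{n-2}$ be smooth and proper, with $\|df\|-|f|^2$ bounded above. Let $\sigma$ be a bounded continuous function such that
\begin{equation}\label{eq:pot}
\sigma\le Sc(Y)+\frac{4(n-1)}n\left(|f|^2-\|df\|\right).
\end{equation}
Then, for every $\eps>0$, the class $[f]$ contains a compact embedded surface whose components $S$ satisfy
$$\int_S\sigma+2\int_{\partial S}H(\partial Y)\le4\pi\chi(S)+\eps\cdot\area(S).$$
\end{theorem}

{\it Example.} Let $Y=\R^{n-2}\times T^2$ carry the metric $w^{-2}g_{flat}$, where $w=w(y)>0$ is any smooth convex function on $\R^{n-2}$ equal to $1+|y|^2$ near infinity. For $f=\frac n2\nabla w$ the right-hand side of \eqref{eq:pot} vanishes identically, and $[f]$ is not represented by spheres. Thus all these metrics are extremal for Theorem \ref{potential}.

\vspace{2mm}
\begin{center}{\sc Sharp Inequalities for Polytopes and Spheres.}\end{center}
\vspace{1mm}

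Call a compact domain $X$ in a Riemannian $n$-manifold {\it polyhedral} if it is the pullback of a convex polytope $P\subset\R^m$, $\dim P=m$, under a smooth map transversal to all faces of $P$. The {\it faces} of $X$ are the non-empty pullbacks of proper faces of $P$. Those of codimension one are denoted by $\partial_i$, and their outward unit normals by $\vec n_i$. Compact manifolds with smooth boundary are polyhedral, and so is $S^2\times P$ with any smooth metric.

\begin{theorem}\label{poly}
Let $X$ be polyhedral, and let $N_i:\partial_i\to S^{n-3}\subset\R^{n-2}$ and $\phi:X\to\R^{n-2}$ be smooth maps with $\langle\phi,N_i\rangle>0$ on $\partial_i$. Assume that

$\bullet$ $H(\partial_i)\ge\|dN_i\|$ for all $i$;

$\bullet$ $\langle\vec n_i,\vec n_j\rangle\le\langle N_i,N_j\rangle$ on every face $\partial_i\cap\partial_j$ of codimension two.

\noindent Then, for every $\eps>0$, the $\phi$-pullback class of $0$ contains a closed embedded surface whose components $S$ satisfy
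$$\int_S Sc(X)\le4\pi\chi(S)+\eps\cdot\area(S).$$
\end{theorem}

\begin{corollary}\label{gromov}
Let $P\subset\R^{n-2}$ be any convex polytope of dimension $n-2$, and let $g$ be a metric on $S^2\times P$ with $Sc(g)\ge\sigma>0$, mean convex faces, and dihedral angles not exceeding those of $P$. Then the infimum of the areas of embedded homologically non-trivial $2$-spheres is at most $8\pi/\sigma$.
\end{corollary}

This was conjectured by Gromov (see \cite{WX}), and Wang and Xie \cite{WX} proved it for $n=4$, together with its version for smooth convex planar domains. The condition $H\geq\|dN\|$ is familiar from scalar-mean comparison theorems; compare with \cite{Bre,WWXZ}.

\vspace{1mm}
{\it Idea of the Proof.} Let $t_i$ be the distance to $\partial_i$ and let $b(t)$ blow up at $t=0$. Use the map $f=\sum b(t_i)N_i$ together with a weight $e^\psi$, where $\nabla\psi=2\sum b(t_i)\nabla t_i$. The angle condition gives $|\nabla\psi|\le2|f|$, and the mean curvature condition makes $-\Delta\psi$ pay for $\|df\|$.

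\vspace{2mm}
The last target, the unit sphere $S^k$, has neither a boundary nor large coverings. Put
$$\kappa=\frac{2k}{k+2},\qquad \eps_k=\min\left\{\kappa,\ (2e/k)^k\right\}.$$

\begin{theorem}\label{sphere}
Let $X$ be a compact Riemannian manifold of dimension $k+2\ge4$ with mean convex, possibly empty, boundary. Let $\phi:X\to S^k$ be a smooth map with $\|d\phi\|\le k$, e.g.\ a $1$-Lipschitz one. Assume that either
\begin{itemize}
\item[(a)] $Sc(X)\ge k(k-1)+2\kappa$, and set $C=k(k-1)$; or
\item[(b)] $Sc(X)>k(k-1)+\eps_k$, and set $C=k(k-1)+\eps_k$.
\end{itemize}
Then, for every $\eps>0$, the pullback class of a point in $H_2(X,\partial X)$ is represented by a finite union of immersed spheres and discs $S$, each of which satisfies
$$\int_S\big(Sc(X)-C\big)+2\int_{\partial S}H(\partial X)\le4\pi\chi(S)+\eps.$$
\end{theorem}

In particular, if $X$ is closed and $Sc(X)\ge k(k-1)+\sigma$ with $\sigma\ge2\kappa$, these spheres have areas at most $(8\pi+\eps)/\sigma$. This is sharp for the product of $S^k$ with the round $2$-sphere of scalar curvature $\sigma$. The range $\sigma\ge2\kappa$ includes the Einstein product $S^2\times S^k$ for every $k\ge2$, and $k=\sigma=2$ gives the statement in the abstract. Here Llarull's constant $k(k-1)$ \cite{Lla} and the area bound of \cite{BBN} appear in one inequality. (Compare with \cite{Ric}, where $S^2\times S^2$ is assumed to be stretched, and with \cite{Str}, which bounds the stable $2$-systole of spin manifolds without a condition on $\phi$.)

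\begin{remark}
We expect that $C=k(k-1)$ works as soon as $Sc(X)>k(k-1)$, but we have not proved this. Below the threshold in (a) we only have (b), where, for instance, $\eps_{10}<0.003$ and $\eps_{20}<10^{-11}$.
\end{remark}

{\it Idea of the Proof.} Slice the cylinder $X\times\R$ down to a surface $\Sigma$, without discarding the second fundamental forms of the slices. They supply the sharp constant, up to two errors. The first is $\Delta_\Sigma t$, which integrates to zero. The second is $\kappa|\nabla_\Sigma t|^2$, which in case (a) is recovered from the decrease of area under the projection to $X$.

\section{Proofs of the Main Results}

We use Gromov's {\it $\mu$-bubbles} \cite{Gro} and the weighted form of {\it torical symmetrization} \cite{FCS,GL,SY}. Three ideas in our treatment of singularities have appeared before. Generic fibres miss the singular set \cite{BZ}. One can gain curvature near this set from a superharmonic function \cite{BHHSZ,BW,KWW}. One can blow up the prescribed mean curvatures there instead of the metric \cite{OAI,Bi}. The expression $|f|^2-\|df\|$ is modelled on estimates for Dirac operators with potentials \cite{WXY}, and an extra radial direction is also used in non-spin proofs of Llarull's theorem \cite{WWXZ}.

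What we add is a pointwise inequality on the last slice which retains its normal frame and its mean curvature vector, and which allows a free boundary.

\subsection{The slicing theorem}
For a smooth function $\psi$ on $Y$, called a {\it weight}, put $\Delta_\psi=\Delta+\langle\nabla\psi,\nabla\,\cdot\,\rangle$ and
$$Sc_\psi=Sc-2\Delta\psi-|\nabla\psi|^2,\qquad H_\psi=H+\partial_{\vec n}\psi.$$
Then
\begin{equation}\label{eq:change}
Sc_{\psi+u}=Sc_\psi-2\Delta_\psi u-|\nabla u|^2.
\end{equation}
Note that $|\sum_j\partial_{\nu_j}f_j|\le\|df\|$ for any map $f$ to $\R^q$ and any orthonormal vectors $\nu_1,\dots,\nu_q$. We call a smooth map $f:(Y,\psi)\to\R^q$ {\it steep} if it is proper and
$$\|df\|+\max\{-Sc_\psi,0\}=o(|f|^2)\quad\text{as }|f|\to\infty.$$

\begin{theorem}\label{slicing}
Let $\dim Y=q+2$, $q\ge0$, let $f:(Y,\psi)\to\R^q$ be steep and let $L\ge1$. There are a compact embedded surface $\Sigma$ in the class $[f]$, meeting $\partial Y$ orthogonally along $\partial\Sigma$, an orthonormal normal frame $\nu_1,\dots,\nu_q$ of $\Sigma$, and a weight $\Psi$ on $\Sigma$ with $H_\Psi(\partial\Sigma)=H_\psi(\partial Y)$, for which the following holds. Put
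$$\eta_j=\Div_\Sigma\nu_j,\qquad \mathcal K=Sc(\Sigma)-2\Delta_\Sigma\Psi-\tfrac12|\eta|^2.$$
At each $x\in\Sigma$, either $\mathcal K\ge L$, or
\begin{equation}\label{eq:slice}
\begin{split}
\mathcal K\ge{}&Sc_\psi(Y)+4|f|^2-4\sum_j\partial_{\nu_j}f_j-2\Big\langle\zeta,\nabla\psi+\sum_j(2f_j+\eta_j)\nu_j\Big\rangle\\
&-(q-1)|\zeta^\perp|^2-(q+1)|\zeta^\top|^2-1/L
\end{split}
\end{equation}
for all $\zeta\in T_xY$ with $|\zeta|\le L$. Here $\zeta^\top$ and $\zeta^\perp$ are the components tangent and normal to $\Sigma$.
\end{theorem}

We need the standard regularity theory; see \cite{Mag} for the interior and \cite{GJ,Gru} for the free boundary. Let $D\Subset Y$ be open, let $\mu$ be a smooth function on $Y$, and let $\Omega$ minimize
\begin{equation}\label{eq:bubble}
\mathcal B(\Omega)=\int_{\partial^*\Omega\cap D\cap\Int Y}e^\psi-\int_\Omega\mu\,e^\psi
\end{equation}
among all Caccioppoli sets in $D$. Then the closure in $D$ of $\partial^*\Omega\cap\Int Y$ is the disjoint union of a relatively closed singular set and a smooth embedded hypersurface $Z$, which meets $\partial Y$ orthogonally along $\partial Z$. The singular set has Hausdorff dimension at most $\dim Y-8$, and is empty if $\dim Y\le7$.

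Let $\nu$ be the normal of $Z$ pointing out of $\Omega$ and let $A=\nabla\nu$. The first and second variations give $\tr A+\partial_\nu\psi=\mu$ and
\begin{equation}\label{eq:stable}
\int_Z\left(|\nabla v|^2-Jv^2\right)e^\psi\ge\int_{\partial Z}II_{\partial Y}(\nu,\nu)\,v^2e^\psi
\end{equation}
for compactly supported $v$, where $J=Ric(\nu,\nu)+|A|^2-\Hess\psi(\nu,\nu)+\partial_\nu\mu$. By the Gauss equation,
\begin{equation}\label{eq:gauss}
2J=Sc_\psi(Y)-Sc_\psi(Z)+|A|^2+\mu^2+2\partial_\nu\mu.
\end{equation}
The singular set is handled by the next lemma, proved in Appendix \ref{appA}.

\begin{lemma}\label{shield}
Let $\mathcal S$ be a compact part of the singular set, $O$ a neighbourhood of $\mathcal S$, and $M\ge1$. There are smooth functions $w\ge1$ and $0\le\varphi\le1$ on $Y$ such that
\begin{itemize}
\item $w<2$ outside $O$, and $\partial_{\vec n}w=0$ on $\partial Y$;
\item $\varphi=0$ near $\mathcal S$, $\varphi=1$ where $w\le8$, and $|d\varphi|\le\sqrt w/M$;
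\item on $Z$, with derivatives taken along $Z$,
$$-\frac{\Delta_\psi w}w\ge M\Big(1-\frac1w\Big)+M|\nabla\log w|-\frac1M.$$
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{slicing}]
We use induction on $q$. For $q=0$ the surface $Y$ is compact. Take $\Sigma=Y$ and $\Psi=\psi$; then \eqref{eq:slice} follows from $|\nabla\psi+\zeta|^2\ge0$. Now let $q\ge1$ and write $f=(f_1,f')$.

\vspace{1mm}
{\it Step 1. The first slice.} Let $\delta\le1/64$ be a small absolute constant. Choose $R\ge4L$ so that
\begin{equation}\label{eq:R}
\|df\|+\max\{-Sc_\psi,0\}\le\delta R^2\quad\text{on }\{R\le|f|\le6R\},
\end{equation}
and put $D=\{|f_1|<4R,\ |f'|<4R\}$. Cover the compact set $\{|f_1|=3R,\ |f'|\le3R\}$ by finitely many coordinate balls, or half-balls in Fermi coordinates, $B\Subset D\cap\{|f_1|>2R\}$. Each $\overline B$ carries a smooth vector field $V$ with $|V|\le1$, tangent to $\partial Y$ and equal to the outward unit normal on the spherical part of $\partial B$. Fix $\Lambda$ larger than all the functions $e^{-\psi}|\Div(e^\psi V)|$.

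Take a smooth odd non-decreasing function $\Theta$ with
$$\Theta(s)=s\ \text{ on }[0,R],\qquad\Theta'\le C_0\Theta^2/R^2\ \text{ on }[R,\infty),\qquad\Theta(2R)\ge\Lambda,$$
where $C_0$ is an absolute constant. To get it, truncate $R\,\theta(s/R)$ at a high level, where $\theta$ is a fixed function that blows up like $(2-s)^{-1}$.

Put $\mu=-2\Theta(f_1)$ and let $\Omega$ minimize \eqref{eq:bubble}; it exists by $BV$ compactness. If $f_1<-2R$ on $B$, the divergence theorem on $B\setminus\Omega$ gives
$$0\le\mathcal B(\Omega\cup B)-\mathcal B(\Omega)\le\int_{B\setminus\Omega}\left(\Div(e^\psi V)-\mu e^\psi\right).$$
The integrand is negative, so $B\subset\Omega$ up to a null set (compare \cite[Section 4]{Bi}). In the same way $\Omega$ misses the balls on which $f_1>2R$.

From now on we keep only the part of the boundary of $\Omega$ in $\{|f_1|<3R,\ |f'|<3R\}$. Its intersection with $\{|f'|\le2R\}$ is compact. Let $Z$ be its regular part, and let $\mathcal S$ be the set of its singular points with $|f'|\le2R$.

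The set $f'(\mathcal S)\subset\R^{q-1}$ is empty or has dimension at most $q-6$. So there is $a\notin f'(\mathcal S)$, with $|a|\le(100RL)^{-1}$, which is a regular value of $f'$ on $Y$, $\partial Y$, $Z$ and $\partial Z$. In the $3$-manifold $\{f'=a\}$, the set $\Omega$ provides a homology, relative to $\partial Y$, between $Z\cap\{f'=a\}$ and a regular level of $f_1$ close to $-3R$. Hence
\begin{equation}\label{eq:class}
[Z\cap\{f'=a\}]=[f].
\end{equation}
Fix a neighbourhood $O$ of $\mathcal S$ and $c_0>0$ with $|f'-a|\ge c_0$ on $O$.

\vspace{1mm}
{\it Step 2. A steep map on the slice.} Apply Lemma \ref{shield} with a large $M\ge\max\{4L,32/c_0\}$, and put $z=\nabla_Z\log w$. Choose a smooth function $\Gamma$ with
$$\Gamma(s)=1\text{ for }s\le2,\qquad\Gamma(s)=\sqrt s/2\text{ for }s\ge8,\qquad0\le s\Gamma'\le\Gamma/2.$$
Let $\varphi_1$ be a cut-off function of $|f'|$ with slope at most $2/R$, equal to $1$ for $|f'|\le R$ and to $0$ for $|f'|\ge2R$. Define
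$$U=Z\cap\{\varphi\varphi_1>0\}\Subset Z,\qquad\lambda=\frac{\Gamma(w)}{(\varphi\varphi_1)^2}\ge1,\qquad\tilde f=\lambda\,(f'-a):U\to\R^{q-1}.$$
Where $\varphi\varphi_1<1$ we have $|f'-a|\ge\min\{c_0,R/2\}$. Therefore $\tilde f$ is proper and $\|d\tilde f\|=O(|\tilde f|^{3/2})$ at infinity. By \eqref{eq:class}, the class $[\tilde f]$ is mapped to $[f]$ by the inclusion.

Where $d\varphi\ne0$ we have $2|d\varphi|/\varphi\le4\lambda/M\le|\tilde f|/8$. Where $d\varphi_1\ne0$, \eqref{eq:R} gives $2|d\varphi_1|/\varphi_1\le4\delta R\lambda\le|\tilde f|/8$. Thus $|d\log\lambda|\le\frac12|z|+\frac14|\tilde f|$ on $U$, and
\begin{equation}\label{eq:dtilde}
4\|d\tilde f\|\le4\lambda\|df'\|+2|\tilde f||z|+|\tilde f|^2\le4\lambda\|df'\|+\tfrac12|z|^2+3|\tilde f|^2.
\end{equation}

\vspace{1mm}
{\it Step 3. The new weight.} Take a relatively compact neighbourhood of $\overline U$ in $Z$. On each of its components take a first eigenfunction of \eqref{eq:stable}, with the Dirichlet condition on the frontier in $Z$. This gives a smooth $v>0$ near $\overline U$ with
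$$-\Delta_\psi v\ge Jv,\qquad\partial_{\vec n}v=II_{\partial Y}(\nu,\nu)\,v\ \text{ on }\partial Z.$$
Put $u=\log v+\frac12\log w$. Since $H(\partial Z)=H(\partial Y)-II_{\partial Y}(\nu,\nu)$, we have $H_{\psi+u}(\partial U)=H_\psi(\partial Y)$. A direct computation on $Z$ gives
$$-2\Delta_\psi u-|\nabla u|^2=-\frac{2\Delta_\psi v}v-\frac{\Delta_\psi w}w+|\nabla u-z|^2+\tfrac12|z|^2.$$
Together with \eqref{eq:change}, \eqref{eq:gauss} and Lemma \ref{shield}, this yields
\begin{equation}\label{eq:descent}
\begin{split}
Sc_{\psi+u}(U)\ge{}&Sc_\psi(Y)+\mu^2+2\partial_\nu\mu+|A|^2+|\nabla u-z|^2\\
&+\tfrac12|z|^2+M(1-1/w)+M|z|-1/M.
\end{split}
\end{equation}

As $U\Subset Z$, the function $Sc_{\psi+u}$ is bounded on $U$, so $\tilde f$ is steep. Apply the induction hypothesis to $(U,\psi+u,\tilde f)$ with $L'=4L+\sup_U|A|^2$. We get $\Sigma$, $\Psi$, normals $\nu_2,\dots,\nu_q$ and the corresponding function $\mathcal K'$. Put $\nu_1=\nu$. Then $\eta_1=\tr_{T\Sigma}A$ and
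\begin{equation}\label{eq:A}
\mathcal K=\mathcal K'-\tfrac12\eta_1^2,\qquad|A|^2\ge\tfrac12\eta_1^2+\sum_{j\ge2}A(\nu_j,\nu_j)^2.
\end{equation}

\vspace{1mm}
{\it Step 4. The alternative.} Fix $x\in\Sigma$. If $\mathcal K'\ge L'$ at $x$, then $\mathcal K\ge L$ by \eqref{eq:A}. So assume that $\mathcal K'$ satisfies the inequality \eqref{eq:slice} for $(U,\psi+u,\tilde f)$. Its case $\zeta=0$, combined with \eqref{eq:dtilde}, \eqref{eq:descent} and \eqref{eq:A}, gives
\begin{equation}\label{eq:crude}
\mathcal K\ge Sc_\psi(Y)+\mu^2-2|d\mu|+|\tilde f|^2-4\lambda\|df'\|+M(1-1/w)-1.
\end{equation}

{\it Case 1: $w>2$.} Then $x\in O$, so $|\tilde f|^2-4\lambda\|df'\|\ge-4\|df'\|^2/c_0^2$. Hence $\mathcal K\ge M/2-C$, where $C$ does not depend on $M$ or $x$. We choose $M$ in Step 2 so large that this is at least $L$.

{\it Case 2: $w\le2$ and $\max\{|f_1|,|f'|\}>R$.} Put $T=(\mu^2+|\tilde f|^2)^{1/2}$. Here $\lambda>1$ is possible only if $|f'|>R$, and so $R\le\lambda R\le2T$. By \eqref{eq:R} and the bound on $\Theta'$, each of $-Sc_\psi(Y)$, $|d\mu|$ and $\lambda\|df'\|$ is at most an absolute multiple of $\delta T^2$. For small $\delta$, \eqref{eq:crude} gives $\mathcal K\ge T^2/2-1\ge R^2/8-1\ge L$.

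{\it Case 3: $w\le2$ and $|f_1|,|f'|\le R$.} Then $\mu=-2f_1$ and $\tilde f=f'-a$ to first order at $x$. Given $|\zeta|\le L$, write $\zeta=\zeta_1\nu_1+\zeta'$ with $\zeta'\in T_xZ$. The induction hypothesis for $\zeta'$ gives
\begin{equation*}
\begin{split}
\mathcal K'\ge{}&Sc_{\psi+u}(U)+4|f'|^2-4\sum_{j\ge2}\partial_{\nu_j}f_j-2\Big\langle\zeta',\nabla\psi+\nabla u+\sum_{j\ge2}(2f_j+\eta_j)\nu_j\Big\rangle\\
&-(q-2)|\zeta'^\perp|^2-q|\zeta^\top|^2-\frac1{2L},
\end{split}
\end{equation*}
where the last term absorbs $1/L'$ and the error $(8R+4L)|a|$. Insert \eqref{eq:descent} and use
$$|\nabla u-z|^2+M|z|\ge2\langle\zeta',\nabla u\rangle-|\zeta'|^2.$$
The mean curvature equation says that $\sum_{j\ge2}A(\nu_j,\nu_j)=-(\partial_{\nu_1}\psi+2f_1+\eta_1)$. By \eqref{eq:A}, therefore,
$$|A|^2-\tfrac12\eta_1^2\ge-2\zeta_1(\partial_{\nu_1}\psi+2f_1+\eta_1)-(q-1)\zeta_1^2.$$
These inequalities add up to \eqref{eq:slice}.
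\end{proof}

\subsection{Proofs of the Gauss--Bonnet inequalities}
For each component $S$ of the surface in Theorem \ref{slicing}, the Gauss--Bonnet formula and the boundary condition give
\begin{equation}\label{eq:GB}
\int_S\big(Sc(S)-2\Delta_S\Psi\big)+2\int_{\partial S}H_\psi(\partial Y)=4\pi\chi(S).
\end{equation}

\begin{proposition}\label{weighted}
Let $f:(Y^n,\psi)\to\R^{n-2}$ be steep, let $\theta\in\{0,1/n\}$, and let $\sigma$ be a bounded continuous function with
\begin{equation}\label{eq:weighted}
\sigma\le Sc_\psi+4(1-\theta)\left(|f|^2-\|df\|\right)-4\theta|f||\nabla\psi|.
\end{equation}
Then, for every $\eps>0$, the class $[f]$ contains a compact embedded surface whose components satisfy $\int_S(\sigma-\eps)+2\int_{\partial S}H_\psi\le4\pi\chi(S)$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{slicing} to $(1-\theta)f$ with a large $L\ge\max\{\sup\sigma,1/\eps\}$. By \eqref{eq:GB}, it suffices to show that $\mathcal K+\frac12|\eta|^2\ge\sigma-\eps$ wherever \eqref{eq:slice} holds.

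By steepness, the choice $\zeta=0$ does this outside a compact set independent of $L$. On this compact set we take $\zeta=-2\theta\sum f_j\nu_j$, which is allowed for large $L$. We have $\frac12|\eta|^2-2\langle\zeta,\sum\eta_j\nu_j\rangle\ge-2|\zeta|^2$, so the total coefficient of $|f|^2$ is
$$4(1-\theta)^2+8\theta(1-\theta)-4(n-1)\theta^2=4(1-\theta).$$
The other terms are at least $Sc_\psi-4(1-\theta)\|df\|-4\theta|f||\nabla\psi|-\eps$.
\end{proof}

Steepness can be arranged at an arbitrarily small cost.

\begin{lemma}\label{steepen}
Let $f$ be smooth and proper with $\|df\|\le|f|^2+C$. For $\delta>0$ put $f^\delta=f+\delta(1+|f|^2)^{1/8}f$. Then $[f^\delta]=[f]$, we have $|f|^2+\|df^\delta\|=o(|f^\delta|^2)$ at infinity, and
$$|f^\delta|^2-|f|^2\ge\|d(f^\delta-f)\|+|f^\delta-f|+\delta\left(|f|^2-C'\right),$$
where $C'$ depends only on $C$. In particular, $f^\delta$ is steep if $Sc_\psi\ge-const\cdot(1+|f|^2)$.
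\end{lemma}

\begin{proof}
With $p=(1+|f|^2)^{1/8}$ we have $\|d(pf)\|\le\frac54p\|df\|$ and $|f^\delta|^2-|f|^2\ge2\delta p|f|^2$. It remains to note that $p\to\infty$ at infinity, and that $p\,(\frac34|f|^2-|f|-\frac54C)\ge|f|^2-C'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{potential}]
By \eqref{eq:pot} we have $Sc\ge\sigma-4|f|^2$, so $f^\delta$ is steep for $\psi=0$. It satisfies \eqref{eq:pot} with $\sigma-O(\delta)$ in place of $\sigma$. Apply Proposition \ref{weighted} with $\theta=1/n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cube}]
If one of the faces $\partial_{\pm,i}$ is empty, then $h=0$ and the empty surface will do. Otherwise put $Y=X\setminus\partial_{eff}$, $t=\dist(\cdot,\partial_{eff})$ and
$$x_i=\Big(\frac{d_i}2-\dist(\cdot,\partial_{+,i})\Big)_+-\Big(\frac{d_i}2-\dist(\cdot,\partial_{-,i})\Big)_+,\qquad\bar f_i=\frac\pi{d_i}\tan\frac{\pi x_i}{d_i}.$$
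The linear homotopy from $(2x_i/d_i)_i$ to $\phi$ consists of maps of pairs, so the fibres of $\bar f$ represent $h$. The map $\bar f$ is locally Lipschitz on $Y$, and
$$|d\bar f_i|\le\bar f_i^2+\frac{\pi^2}{d_i^2}\ \text{ a.e.},\qquad\frac1t-const\le|\bar f|\le\frac{\sqrt{n-2}}t.$$
For $0<\delta<1$, mollification and a partition of unity give a smooth $f$ on $Y$ with $|f-\bar f|\le\delta$ and $\|df\|\le|f|^2+\pi^2\sum d_i^{-2}+\delta$.

Theorem \ref{potential} now gives the result for any constant larger than $C_n(d_i)$. To get below $C_n(d_i)$ we add a small weight. Put
$$\mathcal L\psi=-2\Delta\psi-\frac{\sqrt2}t|\nabla\psi|.$$
The following is proved in Appendix \ref{appB}.

\begin{lemma}\label{barrier}
For every compact $K\subset Y$ there is a smooth function $\psi$ on $Y$ with $\mathcal L\psi\ge0$ on $Y$, $\mathcal L\psi>0$ on $K$, $\partial_{\vec n}\psi\ge0$ on $\partial Y$, and $|\nabla\psi|=O(t^{-3/4})$.
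\end{lemma}

For such a $\psi$ we have $\Delta\psi\le0$, so $f^\delta$ is steep for the weight $\delta\psi$. Since $4\sqrt{n-2}\le\sqrt2\,n$, we have $\frac4n|f^\delta|\le\sqrt2/t+O(\delta t^{-5/4})$. By Lemma \ref{steepen}, the right-hand side of \eqref{eq:weighted} for $f^\delta$, $\delta\psi$ and $\theta=1/n$ is at least
$$Sc(X)-C_n(d_i)+\delta\left(\mathcal L\psi+\tfrac12t^{-2}-C_1\right)-C_2\delta^2t^{-2}.$$
Here $C_1$ depends on neither $\delta$ nor $\psi$, and $C_2$ does not depend on $\delta$.

Choose $\psi$, and multiply it by a large constant, so that $\mathcal L\psi\ge C_1+1$ on the compact set $\{\frac14t^{-2}\le C_1+1\}$. Then take $\delta$ with $C_2\delta\le\frac14$. Now \eqref{eq:weighted} holds with $\sigma=Sc(X)-C_n(d_i)+\delta$, and $H_{\delta\psi}\ge H$. Proposition \ref{weighted} with $\eps=\delta/2$ finishes the proof.
\end{proof}

\subsection{Proofs for polytopes}
We use the following lemma, proved in Appendix \ref{appB}.

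\begin{lemma}\label{corners}
Let $X$ be polyhedral and let $C_0,\eps>0$. There are smooth functions $\psi_0:X\to\R$ and $\vartheta:X\to[0,1)$ such that $\vartheta=0$ on all faces of codimension at least three, $Sc_{\psi_0}\ge Sc-\eps$, and
$$\partial_{\vec n_i}\psi_0>C_0\left(1-\vartheta+|d\vartheta|\right)\quad\text{on each }\partial_i.$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{poly}]
{\it Step 1. Strict inequalities for all pairs of faces.} At a boundary point, the vectors $N_i$ lie in the open hemisphere centred at $\phi/|\phi|$. Given a function $\vartheta:X\to[0,1)$, let $N_i'$ be the point at the fraction $\vartheta$ of the arc from $\phi/|\phi|$ to $N_i$. Then $\langle\phi,N_i'\rangle>0$ and
$$\|dN_i'\|\le\|dN_i\|+C_0(1-\vartheta+|d\vartheta|),$$
with $C_0$ independent of $\vartheta$. Take $\vartheta$ and $\psi_0$ from Lemma \ref{corners}. We claim that
\begin{equation}\label{eq:strict}
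H_{\psi_0}(\partial_i)>\|dN_i'\|,\qquad\langle\vec n_i,\vec n_j\rangle<\langle N_i',N_j'\rangle\ \text{ on }\partial_i\cap\partial_j\text{ for all }i\ne j.
\end{equation}
The first inequality is clear. So is the second at points where $N_i'=N_j'$, because $\vec n_i\ne\vec n_j$. At any other point $\vartheta>0$, so $\partial_i\cap\partial_j$ has codimension two and the hypothesis applies. The claim follows since the radial contraction of a hemisphere by a factor $\vartheta<1$ strictly decreases distances.

\vspace{1mm}
{\it Step 2. The map and the weight.} Extend $\partial_i$ and $N_i'$ slightly beyond $X$. Near $\partial_i$, let $t_i$ be the signed distance to the extended face, positive in $\Int X$, and extend $N_i'$ to be constant along the gradient lines of $t_i$. By \eqref{eq:strict} there is $t_0>0$ such that, in $X$,
$$-\Delta_{\psi_0}t_i\ge\|dN_i'\|\quad\text{and}\quad\langle\phi,N_i'\rangle>0\quad\text{where }t_i\le t_0,$$
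$$\langle\nabla t_i,\nabla t_j\rangle\le\langle N_i',N_j'\rangle\quad\text{where }t_i,t_j\le t_0.$$
Let $b\ge0$ be a smooth non-increasing function, equal to $t^{-2}$ near $0$ and to $0$ for $t\ge t_0$. On $Y=\Int X$ put
$$f=\sum_ib(t_i)N_i',\qquad\psi=\psi_0-2\sum_i\int_{t_i}^{t_0}b.$$
By \eqref{eq:change},
\begin{equation*}
\begin{split}
Sc_\psi&=Sc_{\psi_0}+4\sum_i\big(|b'(t_i)|-b(t_i)\Delta_{\psi_0}t_i\big)-4\Big|\sum_ib(t_i)\nabla t_i\Big|^2\\
&\ge Sc-\eps+4\|df\|-4|f|^2.
\end{split}
\end{equation*}
Also $\langle f,\phi\rangle\ge c\sum b(t_i)$ for some $c>0$. Hence $f$ is proper, $[f]$ is the $\phi$-pullback class of $0$, and $\|df\|=O(|f|^{3/2})$ at infinity. By Lemma \ref{steepen}, Proposition \ref{weighted} applies to $f^\delta$ with $\theta=0$ and $\sigma=Sc-\eps-O(\delta)$. Since $\eps$ and $\delta$ are arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gromov}]
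Place the origin inside $P$. Let $\phi$ be the projection to $P$ and let $N_i$ be the constant outward Euclidean normals of the facets. A dihedral angle $\alpha$ satisfies $\langle\vec n_i,\vec n_j\rangle=-\cos\alpha$, so Theorem \ref{poly} applies. For $\eps<\sigma$, all components of the resulting surface are spheres of area at most $8\pi/(\sigma-\eps)$. Their sum is $[S^2]\ne0$, so one of them is homologically non-trivial.
\end{proof}

\subsection{Proof for spheres}
\begin{proof}[Proof of Theorem \ref{sphere}]
{\it Step 1. An inequality on the cylinder.} Let $Y=X\times\R$ with the product metric, let $t$ be the last coordinate, and let $q=k+1$. We may assume that $-e_1\in S^k$ is a regular value of $\phi$ and of $\phi|_{\partial X}$. For non-negative smooth functions $b,F,G$ of $t$, chosen below, put
$$f=F\phi+Ge_1:Y\to\R^{k+1},\qquad\psi=\psi(t),\quad\psi'=k-2b.$$
In our choices, $F-G$ will be a diffeomorphism of $\R$, with $F>0$ at its zero. Then $f$ is proper and its zero set is a transversally cut copy of $\phi^{-1}(-e_1)$. The bounds $\|df\|\le|f|^2+const$ and $|Sc_\psi|\le const\cdot(1+|f|^2)$ will also be evident.

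Apply Theorem \ref{slicing} to $f^\delta$. On $\Sigma$ put
$$\xi=|\nabla_\Sigma t|,\qquad\tau=(\partial_{\nu_1}t,\dots,\partial_{\nu_q}t),\qquad s=\langle\tau,\phi\rangle\le|\tau|=\sqrt{1-\xi^2}.$$
Since $\partial_t$ is parallel, $\Delta_\Sigma t=-\langle\tau,\eta\rangle$. We use \eqref{eq:slice} with
$$\zeta=-\partial_t^\perp-\frac k{k+2}\,\partial_t^\top.$$
The terms containing $\zeta$ add up to
$$(k-4b)\Big(1-\frac{2\xi^2}{k+2}\Big)+4\langle\tau,f^\delta\rangle-2\Delta_\Sigma t\ \ge\ k-4b-\kappa\xi^2+4\langle\tau,f^\delta\rangle-2\Delta_\Sigma t.$$
By Lemma \ref{steepen} we may now replace $f^\delta$ by $f$ in the inequality, at the cost of $O(\delta)$. Moreover,
$$Sc_\psi(Y)=Sc(X)+4b'-(k-2b)^2,\qquad|f|^2\ge(F-G)^2,$$
$$\sum_j\partial_{\nu_j}f_j\le F's+kF+|G'|,\qquad\langle\tau,f\rangle\ge Fs-G.$$
Write $\sigma=Sc(X)-k(k-1)$. Wherever \eqref{eq:slice} holds we get
$$Sc(\Sigma)-2\Delta_\Sigma(\Psi-t)\ge\sigma-\kappa\xi^2+4E-O(\delta)-1/L,$$
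where
\begin{equation}\label{eq:E}
E=b'+(k-1)b-b^2+(F-G)^2-kF-(F'-F)s-|G'|-G.
\end{equation}
At the other points the left-hand side is at least $L+\frac12|\eta|^2-2|\eta|\ge L-2$.

The surface meets $\partial X\times\R$ orthogonally, so $\int_S\Delta_St=0$ for every component $S$. Also $H_\psi=H$. Thus, by \eqref{eq:GB}, whenever $4E-\kappa\xi^2\ge-\ell$ for a non-negative continuous function $\ell$ of $\xi$, we obtain
\begin{equation}\label{eq:cyl}
\int_S(\sigma-\ell-\eps')+2\int_{\partial S}H\le4\pi\chi(S),
\end{equation}
with $\eps'>0$ as small as we wish.

\vspace{1mm}
{\it Step 2. Inequality \eqref{eq:cyl} with $\ell=\kappa\xi^2$.} Let $\gamma>0$ be small. Take smooth non-increasing functions $b_0$ and $G$ with slopes at most $\gamma$, vanishing for $t\ge0$, such that $b_0\le\frac12$, $b_0=\frac12$ on the support of $G$, and $G\to\infty$ as $t\to-\infty$. Put $F=e^t$ and $b=e^t+b_0$. Then
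$$E=\big[(k-1)b_0-b_0^2+G^2-G\big]+b_0'-|G'|-2e^t(b_0+G).$$
The bracket is non-negative because $k\ge2$. Since $b_0+G\le2\gamma|t|$, we get $E\ge-4\gamma$, and this error is absorbed in $\eps'$.

\vspace{1mm}
{\it Step 3. Inequality \eqref{eq:cyl} with $\ell=\eps_k$.} If $\eps_k=\kappa$, this follows from Step 2. So we may assume that $\eps_k=(2e/k)^k$ and $k\ge4$. For $t\le0$ put $F=0$, $G=|t|/2$ and $b=\frac12$. Then $4E\ge2k-6>\kappa$.

For $t\ge0$ put $G=0$, $F=e^t-1$ and $b=F+y$, where $0\le y\le\frac12$. Let $m=k+\frac12$. Since $s\le1-\xi^2/2$, \eqref{eq:E} gives
$$E=y'+y(k-1-2F-y)+1-s\ge y'+(m-2e^t)y+\xi^2/2.$$
The function $p(t)=\exp(mt-2e^t+2)$ increases on $[0,t_*]$, where $t_*=\log(m/2)$. Set
$$I=\int_0^{t_*}p,\qquad y(t)=\frac1{2Ip(t)}\int_t^{t_*}p\ \text{ for }t\le t_*,\qquad y(t)=0\ \text{ for }t\ge t_*.$$
Then $y$ decreases from $\frac12$ to $0$, and $y'+(m-2e^t)y\ge-1/(2I)$. As $\kappa<2$, we get $4E-\kappa\xi^2\ge-2/I$.

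On $[0,t_*]$ we have $(\log p)''\ge-m$, while $p'(t_*)=0$ and $t_*\ge m^{-1/2}$. Hence
$$I\ge\frac{p(t_*)}{\sqrt{em}}=\frac e{\sqrt2}\Big(\frac m{2e}\Big)^k>2\Big(\frac k{2e}\Big)^k,$$
that is, $2/I<\eps_k$. The functions $b,F,G$ are continuous and have corners only at $0$ and $t_*$. Since $E$ is concave in $(b',F',G')$, mollifying the corners costs arbitrarily little, and $4E-\kappa\xi^2\ge-\eps_k$ still holds.

\vspace{1mm}
{\it Step 4. Projection to $X$.} The projection $S\to X$ has Jacobian $\sqrt{1-\xi^2}$ and does not increase the length element of $\partial S$. In case (a) we use Step 2. As $\sigma\ge2\kappa$,
$$\sigma-\ell=\sigma-\kappa\xi^2\ge\sigma(1-\xi^2/2)\ge(Sc(X)-C)\sqrt{1-\xi^2}.$$
In case (b) we use Step 3, where $\sigma-\ell=Sc(X)-C$.

In both cases $\sigma-\ell\ge c>0$, with $c$ independent of $\eps'$. For $\eps'<c$, \eqref{eq:cyl} gives $\chi(S)>0$, so $S$ is a sphere or a disc. Its projection satisfies the required inequality with right-hand side $4\pi\chi(S)/(1-\eps'/c)$. Finally, since $\dim X\ge4$, a $C^1$-small perturbation makes the projection an immersion.
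\end{proof}

\appendix
\section{Proof of Lemma \ref{shield}}\label{appA}

If $\mathcal S$ is empty, take $w=\varphi=1$. Otherwise $d=\dim Z\ge7$ and $\mathcal H^{d-6}(\mathcal S)=0$.

Cover $\mathcal S$ by finitely many charts, relatively compact in $D$, in which the metric is $C^0$-close to the Euclidean one. Near $\partial Y$ use half-balls in Fermi coordinates. Fix a compactly supported cut-off function $\beta$ in each chart, with $\partial_{\vec n}\beta=0$, so that every $y\in\mathcal S$ has a chart in which $\beta=1$ on a ball of fixed radius around $y$. In this chart put, for small $r>0$,
$$\rho=\left(|x-y|^2+r^2\right)^{1/2},\qquad G_{y,r}=\beta\cdot\left(\rho^{3-d}+\bar\rho^{\,3-d}\right).$$
Here $\bar\rho$ is defined in the same way as $\rho$, with the mirror image of $y$ in $\partial Y$; in an interior chart this term is omitted. Then $\partial_{\vec n}G_{y,r}=0$ and
\begin{equation}\label{eq:kernel}
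G_{y,r}\le C\dist(\cdot,y)^{3-d},\qquad G_{y,r}\ge c\,r^{3-d}\ \text{ on }B_{4r}(y).
\end{equation}

The mean curvature of $Z$ is bounded. If the metric is close enough to the Euclidean one, then along $Z$
$$\tfrac12\Delta_\psi\rho^2\ge d-\tfrac14-C\rho,\qquad(d-1)|\nabla\rho|^2\le d-\tfrac34.$$
Therefore
$$\Delta_\psi\rho^{3-d}=(d-3)\rho^{1-d}\left((d-1)|\nabla\rho|^2-\tfrac12\Delta_\psi\rho^2\right)\le-(d-3)\rho^{1-d}\left(\tfrac12-C\rho\right),$$
and the same holds for $\bar\rho$. For small $\rho$ this negative term dominates $M(\rho^{3-d}+|\nabla\rho^{3-d}|)$. The derivatives of $\beta$ are supported at a definite distance from $y$. Hence
\begin{equation}\label{eq:super}
\Delta_\psi G_{y,r}+M\left(G_{y,r}+|\nabla G_{y,r}|\right)\le C_M\quad\text{on }Z,
\end{equation}
with $C_M$ independent of $y$ and $r$.

Cover $\mathcal S$ by finitely many balls $B_{r_i}(y_i)$, $y_i\in\mathcal S$, with $\sum r_i^{d-6}\le\alpha$, and put
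$$w=1+\sum_ir_i^{d-6}G_{y_i,r_i}.$$
For small $\alpha$, \eqref{eq:kernel} gives $w<2$ outside $O$, and \eqref{eq:super} gives
$$\Delta_\psi w+M(w-1+|\nabla w|)\le1/M.$$
These are the required properties of $w$. Also $w\ge c\,r_i^{-3}$ on $B_{4r_i}(y_i)$.

Let $\varphi$ be a smoothing, on a scale much smaller than $\min r_i$, of
$$\min_i\min\left\{1,\ \big(\dist(\cdot,y_i)/r_i-2\big)_+\right\}.$$
It vanishes near $\mathcal S$ and equals $1$ outside the balls $B_{4r_i}(y_i)$, on which $w>8$. If $d\varphi(x)\ne0$, there is $i$ with $x\in B_{4r_i}(y_i)$ and $|d\varphi(x)|\le2/r_i\le C\sqrt{r_i\,w(x)}$. For small $\alpha$ this is at most $\sqrt{w(x)}/M$. \qed

\section{Two auxiliary weights}\label{appB}

\begin{proof}[Proof of Lemma \ref{barrier}]
The operator $\mathcal L$ is superadditive and positively homogeneous. Let $\Xi(s)=e^{-M/s}$ for $s>0$ and $\Xi(s)=0$ for $s\le0$. Where $\rho>0$,
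\begin{equation}\label{eq:Xi}
\mathcal L(-\Xi(\rho))=\Xi'(\rho)\left(\frac{2(M-2\rho)}{\rho^2}|\nabla\rho|^2+\mathcal L(-\rho)\right).
\end{equation}

Take Fermi coordinates $(y,t)$ centred at an interior point of $\partial_{eff}\subset\partial X$. Since $\frac38>\frac{\sqrt2}4$,
$$\mathcal L\left(t^{1/4}+|y|^2\right)\ge\Big(\frac38-\frac{\sqrt2}4\Big)t^{-7/4}-\frac Ct>0$$
near this point. For small $r$, the function $\psi_1=-\Xi(r-t^{1/4}-|y|^2)$ therefore has $\mathcal L\psi_1\ge0$ on $Y$, and $\mathcal L\psi_1>0$ on some closed ball $B\subset\Int Y$. It vanishes near $\partial Y$, and $|\nabla\psi_1|=O(t^{-3/4})$.

Next take a Morse function $\rho$ on $Y$ which tends to $-\infty$ at $\partial_{eff}$ and has $\partial_{\vec n}\rho<0$ on $\partial Y$. After adding a constant, $0$ is a regular value and $K\cup B$ lies in one component $Y'$ of $\{\rho>0\}$. By a diffeomorphism compactly supported in $Y'\setminus\partial Y$, move the finitely many critical points in $Y'$ into the interior of $B$.

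Put $\psi_2=-\Xi(\rho)$ on $Y'$ and $\psi_2=0$ elsewhere. Then $\partial_{\vec n}\psi_2\ge0$, and for large $M$ \eqref{eq:Xi} gives $\mathcal L\psi_2>0$ on $Y'\setminus B$. The sum of $\psi_2$ and a large multiple of $\psi_1$ is the required function.
\end{proof}

\begin{proof}[Proof of Lemma \ref{corners}]
By transversality, $X$ is locally diffeomorphic to a convex polyhedral cone. So there is a smooth vector field $V$ with $\langle V,\vec n_i\rangle<0$ on every $\partial_i$.

Each face $F$ extends to a smooth submanifold. Let $r_F$ be the distance to this submanifold near $F$, continued so that $r_F^2$ is smooth on $X$ and positive off $F$. On $X$ it is comparable to $\dist(\cdot,F)$. Let $\ell_F$ be a smooth function vanishing on the extended face, whose gradient along $F$ is the normal component of $V$. For a fixed small $\gamma>0$ and for $0<s\le1$ put
$$\rho_F=\left(r_F^2+s^2\right)^{1/2},\qquad W_F=(\rho_F+\gamma\ell_F)^{-1/2}.$$
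The constants $c,C$ below do not depend on $s$. The function $W_F$ is comparable to $\rho_F^{-1/2}$, and $|\nabla W_F|\le C\rho_F^{-3/2}$. We need three more facts.

(1) If $F\subset\partial_i$, then $\partial_{\vec n_i}r_F^2=O(r_F^2)$ on $\partial_i$, while $\partial_{\vec n_i}\ell_F<0$ on $F$. Hence $\partial_{\vec n_i}W_F\ge c\rho_F^{-3/2}-C$ on $\partial_i$.

(2) If $F\not\subset\partial_i$, then on $\partial_i$ we have $\rho_F\ge c\rho_{F\cap\partial_i}$, where $F\cap\partial_i$ is a face of larger codimension. If this intersection is empty, then $\rho_F\ge c$ on $\partial_i$.

(3) If $\codim F\ge3$, then near $F$ we have $\Delta r_F^2\ge6-Cr_F$ and $|\nabla\rho_F|\le1$, so
$$\Delta W_F\le\left(-\tfrac32+\tfrac54+C\gamma+Cr_F\right)\rho_F^{-5/2}.$$
For small $\gamma$ it follows that $\Delta W_F\le C$ on $X$.

Fix a large number $\Lambda$ and put
$$W_{j,s}=\sum_{\codim F\ge j}\Lambda^{\codim F}\,W_F.$$
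By (1) and (2), on each $\partial_i$,
$$\partial_{\vec n_i}W_{j,s}\ge c\sum_{\codim F\ge j}\rho_F^{-3/2}-C.$$
In particular $\partial_{\vec n_i}W_{1,s_0}>0$ for some small $s_0$, which we fix. Let $W$ be the sum of $W_{3,s}$ and a large fixed multiple of $W_{1,s_0}$. Then, uniformly in $s$,
$$W\ge c,\qquad\Delta W\le C,\qquad\partial_{\vec n_i}W\ge c\left(|\nabla W|+W^3\right),$$
and $W\ge cs^{-1/2}$ on the faces of codimension at least three.

Put $\psi_0=\log(1+\delta W)$. Then $Sc_{\psi_0}\ge Sc-2C\delta$ and
$$\partial_{\vec n_i}\psi_0\ge c|\nabla\psi_0|+\frac{c\,\delta W^3}{1+\delta W}.$$
Choose $\delta$ so that $2C\delta\le\eps$ and $c\delta^{-2}>2C_0$. The last term then exceeds $C_0$ where $\psi_0\ge\log2$, and it exceeds $C_0\delta'$ everywhere for some $\delta'\in(0,1)$.

Let $\beta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\log2]$ and to $0$ on some half-line $[T,\infty)$, with $|\beta'|\le c/C_0$. Take $s$ so small that $\psi_0\ge T$ on the faces of codimension at least three. Then $\psi_0$ and $\vartheta=(1-\delta')\beta(\psi_0)$ have the required properties.
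\end{proof}

\end{document}
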